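# Malgrange's theorem for canonical co-rank one foliations on normal complex spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a co-rank one foliation with canonical singularities on a normal complex space has local holomorphic first integrals, and that the space is klt, provided both are smooth in codimension two. This removes from a theorem of Spicer and Svaldi the assumptions that the singularity be three-dimensional, isolated and $\mathbb Q$-factorial. We also allow Morse and quotient singularities in codimension two, and we classify the foliations which arise.

## Introduction

In this paper the minimal model program (MMP) is used to produce first integrals of foliations on spaces which are only assumed to be normal.

### First integrals

Malgrange [Mal76] proved that a co-rank one foliation on a smooth germ has a holomorphic first integral if its singular set has codimension at least three. On singular germs this can fail. Cerveau and Lins Neto [CLN08] recovered the result for foliations defined by a 1-form, under cohomological and extension conditions on the germ. Cascini and Spicer [CS26, Theorem 4.7] give a version for germs which are assumed to have rational singularities.

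Spicer and Svaldi [SS22, Theorem 5.1] proved that an isolated canonical foliation singularity on an isolated, analytically $\mathbb Q$-factorial threefold germ has a holomorphic first integral. They raised the problem of removing $\mathbb Q$-factoriality, and solved it for terminal foliations on threefolds. We solve it for canonical foliations, in every dimension and for non-isolated singularities.

**Theorem 0.1.** *Let $P\in X$ be a germ of a normal complex space and let $\mathcal F$ be a co-rank one foliation on $X$ with canonical singularities. Suppose that $X$ and $\mathcal F$ are smooth outside an analytic subset of codimension at least three.*

*Then $\mathcal F$ has a non-constant holomorphic first integral. Moreover, $K_X$ is $\mathbb Q$-Cartier and $X$ is klt.*

Only $K_{\mathcal F}$ is assumed to be $\mathbb Q$-Cartier. A priori the conormal sheaf need not become invertible on any quasi-étale cover, and this is the main difficulty.

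Smoothness in codimension two can be relaxed. Call $\mathcal F$ **exact** at a point if its conormal sheaf is generated there by $df$ for some holomorphic $f$. Equivalently, it has a first integral with reduced fibres. Call it **quasi-exact** if it becomes exact on a quasi-étale cover of the germ. Smooth foliations, the Morse singularity $d(x_1x_2)$, and their quasi-étale quotients are quasi-exact.

**Theorem 0.2** (= Theorem 5.1). *A canonical co-rank one foliation on a normal complex space $X$ is quasi-exact everywhere if and only if it is quasi-exact outside an analytic subset of codimension at least three. In that case $X$ is klt.*

This implies Theorem 0.1. One cannot replace "three" by "two", or "canonical" by "log canonical" or "numerically canonical"; see §5.3. We also obtain a classification.

**Theorem 0.3** (= Theorem 5.2). *Locally, and after a quasi-étale $\mathbb Z/m_1\times\mathbb Z/m_2$-cover, a foliation satisfying the conditions of Theorem 0.2 is defined by a function $f$ on a Gorenstein canonical germ $X$ such that $(X,f^{-1}(t))$ is log canonical for all $t$. Conversely, every such function defines an exact canonical foliation.*

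### Ideas of the proof

In §2 we use the ordinary MMP to construct a small modification $X'\to X$ such that $X'$ is klt and $K_{X'}$ is relatively ample. The obstruction to extending Bott's partial connection to a holomorphic connection should then lie in $H^1(X',\omega_{X'})=0$, which would force $X'=X$. This obstruction is familiar from the study of foliations with trivial canonical class on projective varieties [LPT18, Dru21].

However, a canonical foliation can acquire singularities of codimension two along the exceptional locus of $X'\to X$, and these could give local obstructions. In §3 we cut down to a threefold and show that such singularities always have linear part $d(xy)$, so that there is no local obstruction. Numerical restrictions on contractible singular sets were studied earlier by Brunella and Perrone [BP11]. Our argument uses the separatrices of Cano and Cerveau [CC92] and the Hodge index theorem, in a way reminiscent of combinatorial Morse theory [BB97].

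Once $X$ is known to be klt we use Godbillon–Vey sequences, as in [Mal76, CLN08, SS22].

## 1. Preliminaries

### Notations and conventions

We work with complex spaces of dimension $n\ge2$ and follow the terminology of [KM98]. In particular, klt includes the condition that $K_X$ be $\mathbb Q$-Cartier. Germs are represented by Stein neighbourhoods, which we shrink freely. "General" means outside a countable union of proper analytic subsets. We write $\mathbb D$ for a disc and $\Omega^{[p]}_X$ for the sheaf of reflexive $p$-forms.

### 1.1. Recollection on foliations

A co-rank one foliation $\mathcal F$ on a normal space $X$ is given by a saturated rank one subsheaf $N^*_{\mathcal F}\subset\Omega^{[1]}_X$ whose sections satisfy $\omega\wedge d\omega=0$. We use additive notation for rank one reflexive sheaves, so that $K_X=K_{\mathcal F}+N^*_{\mathcal F}$. The induced foliation on a modification $Y$ is denoted by $\mathcal F_Y$. For a prime divisor $E$ we put $\epsilon(E)=0$ if $E$ is invariant, and $\epsilon(E)=1$ otherwise.

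The foliation is **canonical** if $K_{\mathcal F}$ is $\mathbb Q$-Cartier and, for every modification $\pi$ of an open subset of $X$,
$$K_{\mathcal F_Y}=\pi^*K_{\mathcal F}+\sum a(E,\mathcal F)E\qquad\text{with all }a(E,\mathcal F)\ge0 .$$
Under a quasi-étale cover, $a(E,\mathcal F)+\epsilon(E)$ is multiplied by a ramification index. Hence the pull-back of a canonical foliation is canonical, cf. [Dru21, §4].

### 1.2. Quasi-exact foliations

Exactness is preserved by quasi-étale pull-back. So quasi-exactness can be tested on Galois covers, and it both ascends and descends along quasi-étale covers.

**Lemma 1.1.** *Suppose that $\mathcal F$ is quasi-exact on $X$.*

1. *$N^*_{\mathcal F}$ is $\mathbb Q$-Cartier, and $\mathcal F$ has local non-constant holomorphic first integrals.*
2. *If $N^*_{\mathcal F}$ is invertible, then $\mathcal F$ is exact.*
3. *If $n\ge3$, the restriction of $\mathcal F$ to a general member $T$ of a very ample linear system is quasi-exact.*

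*Proof.* Take a Galois quasi-étale cover of a germ, with group $\Gamma$, on which $df$ generates the conormal sheaf and $f$ vanishes at the base point. The products of the conjugates of $df$ and of $f$ give (1).

If $\omega=u\,df$ is an invariant generator, then $d\sum_\gamma\gamma^*f=(\sum_\gamma1/\gamma^*u)\,\omega$. The factor is a unit, which gives (2).

In (3), $T$ is normal and meets the singular sets of $X$ and $\mathcal F$ in codimension at least two. Outside these sets it is tangent to $\mathcal F$ only at isolated points, by a dimension count. So the induced normal cover of $T$ is quasi-étale, and $df$ has no divisorial zeros on it. ∎

### 1.3. Singularities in codimension two

We will meet two types of singular foliation $\mathcal G_0$ on $(\mathbb C^2,0)$.

* **Reduced:** in formal coordinates, $\mathcal G_0$ is defined by $dx/x+b\,dy/y$, where $y\nmid b$ and $b(0)\notin\mathbb Q_{<0}$.
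* **Poincaré–Dulac:** $\mathcal G_0$ is generated by $x\partial_x+(ky+x^k)\partial_y$ for an integer $k\ge1$.

We say that a foliation has **transverse type** $\mathcal G_0$ at a point of a codimension two subvariety $Z$ if locally
$$(X,Z)\cong(\mathbb C^2/\Gamma\times\mathbb D^{n-2},\ 0\times\mathbb D^{n-2})$$
and the foliation is induced by $\mathcal G_0$. Here $\Gamma$ is a finite group which preserves $\mathcal G_0$ and acts freely off the origin.

**Proposition 1.2.** *Let $\mathcal F$ be canonical, let $X'\to X$ be a small projective modification with $X'$ klt, and let $Z\subset X'$ be irreducible of codimension two. Then at some point of $Z$, either $\mathcal F_{X'}$ is quasi-exact, or it has reduced or Poincaré–Dulac transverse type.*

*Proof.* Near a general point of $Z$, the space $X'$ is $\mathbb C^2/\Gamma\times\mathbb D^{n-2}$ [GKKP11, §9], [GK20, Lemma 5.8]. We may assume that the foliation on the smooth chart is singular along $0\times\mathbb D^{n-2}$. By [LPT18, Propositions 3.3 and 3.5], it is generically the pull-back by a submersion of one of the two types above.

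The argument there is local, and only needs $a(E,\mathcal F)\ge0$ for divisors $E$ dominating an open piece of $Z$. This holds even if $E$ is only defined locally on $X'$. Suppose that $a(E,\mathcal F)<0$, and let $Y$ be a resolution of $X'$ on which $E$ does not appear. Smooth foliations are canonical, so the centre of $E$ is open in a codimension two component of $\operatorname{Sing}\mathcal F_Y$. Blow up this component, resolve, and repeat. After finitely many steps $E$ appears on a modification of $X$ [KM98, Lemma 2.45], a contradiction.

To make the product structure equivariant, take $n-2$ vector fields tangent to the foliation which span the tangent space of $0\times\mathbb D^{n-2}$. Average them over $\Gamma$ and apply their flows successively to $\mathbb C^2\times0$. ∎

### 1.4. Rational singularities

Let $X$ have rational singularities, for instance let it be klt. We use two facts.

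* **(R1)** Reflexive forms pull back to holomorphic forms on a resolution. A pulled back 1-form restricts to zero on every submanifold contained in a fibre. These are the extension and functorial pull-back theorems of [KS21, §1].
* **(R2)** The sheaves $\mathcal O_X$ and $\omega_X$ are Cohen–Macaulay. Hence removing an analytic subset of codimension at least three does not change their $H^1$ [Sch61].

## 2. A small modification

Here we construct the model on which the rest of the proof takes place.

**Theorem 2.1.** *Let $\mathcal F$ be a canonical co-rank one foliation on a normal germ $P\in X$, with $K_{\mathcal F}\sim0$. Suppose that $\mathcal F$ is quasi-exact outside an analytic subset $B$ of codimension at least three.*

*Then there is a small projective modification $\phi\colon X'\to X$ such that $X'$ is klt and $K_{X'}$ is $\phi$-ample.*

### 2.1. Poles of pluriconormal forms

Choose a resolution $\pi\colon Y\to X$ with simple normal crossing exceptional divisor $E=\sum E_i$ and a $\pi$-ample divisor $H=-\sum h_iE_i$, where all $h_i>0$. Let $L$ be the saturation of $N^*_{\mathcal F_Y}$ in $\Omega^1_Y(\log E)$. Then $L=N^*_{\mathcal F_Y}+\sum(1-\epsilon(E_i))E_i$, and $L$ has non-zero residue along $E_i$ exactly when $E_i$ is invariant. We have
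$$K_Y+E\sim L+\sum a_iE_i,\qquad a_i:=a(E_i,\mathcal F)+\epsilon(E_i)\ge\epsilon(E_i).\tag{2.1}$$

The next lemma is in the spirit of the extension theorems of [Fle88, GKKP11].

**Lemma 2.2.** *Suppose that $L\sim_{\mathbb Q}\Delta+\sum b_iE_i$, where $\Delta\ge0$ has no exceptional component. Then all $b_i\ge0$.*

*Proof.* A multiple of the given divisor comes from a section $s$ of $\mathcal O_X(mN^*_{\mathcal F})$. Suppose that $\pi(E_i)\not\subset B$. Near a general point of $\pi(E_i)$, the section $s$ becomes $g\,(df)^m$ on a finite cover, with $f$ and $g$ holomorphic. Ramification along $E_i$ preserves the sheaf of logarithmic forms, so $s$ is logarithmic along $E_i$. Hence $b_i\ge0$.

Now suppose that $\min b_i/h_i=-c<0$, the minimum being attained at $E_0$. Then $\pi(E_0)\subset B$, so a component $F$ of a general fibre of $E_0\to\pi(E_0)$ has dimension at least two. Since
$$L\sim_{\mathbb Q}\Delta+\sum_{i\ne0}(b_i+ch_i)E_i+cH,$$
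the line bundle $L|_F$ is big.

It injects into $\Omega^1_Y(\log E)|_F$, which has a filtration whose quotients are $\Omega^1_F(\log(E-E_0)|_F)$ and copies of $\mathcal O_F$. By the Bogomolov–Sommese theorem [EV92, Corollary 6.9], an invertible subsheaf of any of these has Iitaka dimension at most one. This is a contradiction. ∎

### 2.2. Proof of Theorem 2.1

**Step 1.** *We run an MMP.*

For rational $\delta>0$, let $I_\delta$ be the set of $i$ such that $E_i$ is not in the relative stable base locus of $K_Y+E+\delta H$. It increases with $\delta$, so it equals a fixed set $I$ for all small $\delta$. By Lemma 2.2 and (2.1), every $i\in I$ has $a_i=0$. In particular the corresponding $E_i$ is invariant.

Fix a small $\delta$. The pair $(Y,E+\delta H)$ is klt. Its MMP with scaling of $H$ over the germ $X$ terminates with a good minimal model $Y'$ [Fuj22, Theorems 1.7 and 1.8]. Every step is $H$-positive, hence $(K_Y+E)$-negative. So $(Y',E')$ is dlt, where $E'$ is the transform of $E$. The components $E'_i$ of $E'$ are $\mathbb Q$-Cartier and have $i\in I$. Therefore
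$$K_{Y'}+E'\sim L':=N^*_{\mathcal F_{Y'}}+E'.$$

If $E'=0$, we take $X'$ to be the canonical model of $Y'$ over $X$. Suppose from now on that $E'\neq0$.

**Step 2.** *We trivialise a multiple of $L'$ on a general fibre of $E'$.*

Let $W$ be a component of maximal dimension of the image of $E'$ in $X$. Cut $X$ by $\dim W$ general hyperplanes and localise at a point of $W$. The preimage is a dlt pair $(Y'',E'')$ with $E''$ projective. Each component $F$ of $E''$ is normal and is a component of a general fibre of some $E_i'\to W$.

As $i\in I$, for every small rational $\delta'>0$ the transform of $K_Y+E+\delta'H$ is $\mathbb Q$-linearly equivalent to an effective divisor not containing $E'_i$. Hence $L'|_F$ is pseudo-effective.

Outside codimension three, $(Y',E')$ is locally a quasi-étale quotient of a simple normal crossing pair. So for divisible $m$, the $m$-th power of the residue defines a map
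$$\operatorname{res}_F\colon\mathcal O(mL')|_F\to\mathcal O_F$$
outside codimension two in $F$, and then everywhere by normality. It is non-zero because $E_i'$ is invariant. Since $L'|_F$ is pseudo-effective, it is an isomorphism.

By adjunction, $E''$ with its different is a projective semi-log canonical pair, and its log canonical class is $L'|_{E''}\equiv0$. By Gongyo's theorem [Gon13, Theorem 1.5], such a class is torsion. So, for suitable $m$, the bundle $\mathcal O(mL')|_{E''}$ has a nowhere vanishing section $s$. Each $\operatorname{res}_F(s)$ is a non-zero constant.

**Step 3.** *We contradict the Camacho–Sad formula.* This step is modelled on [SS22, §5.1], which follows an argument of McQuillan.

Let $\Sigma\subset Y''$ be a general complete intersection surface, and write $E''\cap\Sigma=\sum C_j$. This curve is contracted in $X$, so it is negative definite. Put $c_j=|\operatorname{res}_F(s)|^{1/m}>0$, where $F\supset C_j$.

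The residues vanish nowhere. Hence, away from the nodes of $\sum C_j$, the foliation on $\Sigma$ is smooth along this curve in orbifold charts. At a node in $C_j\cap C_l$ the surface is smooth, and the foliation is defined by a logarithmic form whose residues satisfy $|r_l/r_j|=c_l/c_j$. The Camacho–Sad formula for quotient singularities [DO19, Proposition 3.12] gives
$$-C_j^2=\sum_{\text{nodes on }C_j}\frac{r_l}{r_j}\le\sum_{\text{nodes on }C_j}\frac{c_l}{c_j}.$$
Thus $(\sum c_lC_l)\cdot C_j\ge0$ for all $j$, contradicting negative definiteness. ∎

## 3. Contractible curves of singularities

The following result controls the singularities created by a small modification.

**Theorem 3.1.** *Let $T\to T_0$ be a projective modification of a normal threefold germ $o\in T_0$, with $T$ normal, whose exceptional locus is a curve $C$ over $o$. Let $\mathcal G$ be a co-rank one foliation on $T$ which is quasi-exact on $T\setminus C$. Suppose that at some point of $C$ it has reduced or Poincaré–Dulac transverse type $\mathcal G_0$.*

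*Then $\mathcal G_0$ is defined by a holomorphic form with linear part $d(xy)$.*

### 3.1. The graph of a reduction

By Hironaka's theorem and Cano's theorem [Can04], there is a composition $\pi\colon Y\to T_0$ of blow-ups in codimension at least two with the following properties. It factors through $\rho\colon Y\to T$, the space $Y$ is smooth, and $\mathfrak m_o\mathcal O_Y$ is invertible. The exceptional locus $D=\sum D_i$ has simple normal crossings, and $\mathcal G_Y$ has simple singularities adapted to $D$. We regard $Y$ as a germ along the compact divisor $Y_o=\pi^{-1}(o)$.

We recall what the last property means. Each point has a **type** $\tau\le3$ and formal coordinates in which $\mathcal G_Y$ is defined by
$$\sum_{i=1}^\tau\alpha_i\frac{dx_i}{x_i}\qquad\text{or}\qquad\sum_{i=1}^kp_i\frac{dx_i}{x_i}+\psi(x_1^{p_1}\cdots x_k^{p_k})\sum_{i=2}^\tau\alpha_i\frac{dx_i}{x_i}.$$
Here $1\le k\le\tau$, the $p_i$ are positive integers and $\psi\neq0$ is a non-unit. There is no non-trivial relation with non-negative integer coefficients among the $\alpha_i$ (in the second case, among those with $i>k$).

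The **branches** $\{x_i=0\}$, $i\le\tau$, are the only formal invariant surfaces at the point, and all but at most one of them lie in $D$. The non-invariant components of $D$ are among the other coordinate planes. The **residues** $(r_1:\dots:r_\tau)$ of the branches are $(\alpha_1:\dots:\alpha_\tau)$ and $(p_1:\dots:p_k:0:\dots:0)$ respectively.

We form a finite graph. Its **edges** are the irreducible curves of $\operatorname{Sing}\mathcal G_Y$. An edge which lies in only one component of $D$ is a **trace curve**. The **vertices** are the invariant components of $D$, together with the connected components of the union of the trace curves. We call the latter **trace vertices**, and use them to label the branches not in $D$. The two branches along an edge give its two ends.

A vertex is **compact** if it is a compact component of $D$. All others, including the trace vertices, are **non-compact**. Every compact edge has a compact end.

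Let $e$ be an edge with ends $i,j$. The ratio $(r_i:r_j)$ is constant on $e$ wherever it is defined. We call $i$ a **weak** end of $e$ if this ratio is $(0:1)$. If $i$ is not weak, put $\mu_i(e)=r_j/r_i$.

If $i$ is weak, then $e$ is a curve of saddle-nodes. In this case let $\mu_i(e)$ be minus the Camacho–Sad index of the branch $i$, and let $\iota(e)+1\geq 2$ be the transverse Milnor number.

We use the following facts.

**(F1)** If $r_i=r_j=0$ at a point of $e$, then $e$ has no weak end. If $r_i=0\ne r_j$ at a point, then $\iota(e)=p_j\operatorname{ord}\psi$. Both statements are read off from the normal forms.

**(F2)** On an invariant component $D_i$, the class $D_i|_{D_i}+\sum_e\mu_i(e)\,e$ has degree zero on every compact curve. This is the Camacho–Sad formula, that is, the residue theorem for Bott's meromorphic connection on the normal bundle of $D_i$.

**(F3)** Let $R_i=\sum\iota(e)\,e$ on $D_i$, the sum being over the edges with weak end $i$. Then $R_i\cdot e=0$ for each such edge $e$ which is compact. Indeed, by the normal forms, the local connection forms are logarithmic forms twisted by $R_i$, and their residues along $e$ generate $\mathcal O(R_i)|_e$. These residues glue, because connection forms differ by holomorphic forms.

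**(F4)** The non-compact vertices have weights $m_i\in\mathbb Q_{>0}$, equal to $1$ on trace vertices, such that $(r_i:r_j)=(m_i:m_j)$ on every non-compact edge. Indeed, outside $Y_o$ write $N^*_{\mathcal G_Y}=\rho^*N^*_{\mathcal G}+\sum(m_i-1)D_i$. Near a general point of the edge, quasi-exactness gives a multivalued first integral $f$ vanishing at that point. Its orders along the two branches are $m_i$ and $m_j$.

Finally, we fix a $\pi$-ample $\mathbb R$-divisor $H=-\sum h_iD_i$ with all $h_i>0$, and put $h_i=0$ on trace vertices. We require that the coefficients of $H$ be linearly independent over $\mathbb Q$, and that
$$h_i\,|\mu_i(e)|<h_j\quad\text{for every edge }e\text{ from a non-compact vertex }i\text{ to a compact vertex }j.\tag{3.1}$$
To obtain $H$, start with the nef divisor given by $\mathfrak m_o\mathcal O_Y$, whose support is $Y_o$. Then add a very small general $\pi$-ample exceptional divisor.

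An edge $e$ is **good at** its end $i$ if $i$ is not weak and $\mu_i(e)\in\mathbb Q$. A vertex is **good** if all its edges are good at it. If $i$ is good, then at every singular point on a branch labelled $i$ we have $r_i\ne0$, and all ratios $r_j/r_i$ lie in $\mathbb Q_{\ge0}$.

### 3.2. A few lemmas on good vertices

Let $S$ be a trace vertex. For an edge $e$ at $S$, let $D_e$ be its other end, with coefficient $h_e$ in $-H$. For a point $p\in e$ of type 3, let $e_p$ be the other edge at $S$ through $p$. Given a complex-valued function $u$ on the edges at $S$, put, for compact $e$,
$$\Lambda u(e)=(D_e\cdot e)\,u(e)+\sum_pu(e_p).$$

**Lemma 3.2.** *Suppose that $u$ vanishes on non-compact edges and that $\Lambda u(e)=0$ whenever $u(e)\ne0$. Then $u=0$.*

*Proof.* From $H\cdot e>0$ we get $-(D_e\cdot e)h_e>\sum_ph_{e_p}$. If $u\neq0$, this contradicts $\Lambda u(e)=0$ at an edge maximising $|u(e)|/h_e$. ∎

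We need an invariant of a germ of diffeomorphism $g$ of $(\mathbb C,0)$. Suppose that $g^N=\exp(v\partial_z)$ for some $N\ge1$ and some non-zero $v\in z^2\mathbb C[[z]]$ with $\operatorname{Res}(dz/v)\ne0$. Then put
$$\theta(g)=\frac1{N\operatorname{Res}(dz/v)}.$$
In all other cases put $\theta(g)=0$. The function $\theta$ is invariant under conjugation, and $\theta(g^k)=k\theta(g)$.

The formal centraliser of $\exp(v\partial_z)$ is the product of the flow of $v\partial_z$ and a finite cyclic group. Hence, if $\theta(g)\ne0$, then $\theta$ is a homomorphism on the centraliser of $g$.

**Lemma 3.3.** *Every trace vertex $S$ is good. Its branches converge, and their holonomy around any edge has $\theta=0$.*

*Proof.* We apply Lemma 3.2 three times.

*The vertex $S$ is never weak.* Put $u(e)=\iota(e)$ if $S$ is a weak end of $e$, and $u(e)=0$ otherwise. By (F4), $u$ vanishes on non-compact edges. Suppose that $u(e)\ne0$, and write $D_e=D_i$, so that $\mu_i(e)=0$. At a point $p\in e$ with third branch $j$, (F1) gives $r_S=0\ne r_i$ and $r_j/r_i=u(e_p)/u(e)$. Intersecting (F2) with $e$ now gives $\Lambda u(e)=0$. So $u=0$, and $r_S\neq 0$ at every point.

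*The ratios are rational.* Put $w(e)=\mu_S(e)$. If $e$ is compact and $w(e)\neq0$, intersecting (F2) with $e$ gives $\Lambda w(e)=-(e^2)_{D_e}\in\mathbb Z$. Let $\chi\colon\mathbb C\to\mathbb Q$ be any $\mathbb Q$-linear map with $\chi(1)=0$. By (F4), Lemma 3.2 applies to $\chi\circ w$. Hence $w$ is rational.

*The holonomy.* Since $r_S\ne0$, the branches labelled $S$ converge at the points of type 2. They therefore converge everywhere and glue to a smooth surface germ, which we again call $S$ [CC92, §IV]. Let $\gamma_e$ be a meridian of $e$ in $S$, and let $u(e)$ be the value of $\theta$ on its holonomy. On non-compact edges there are first integrals, so the holonomy has finite order and $u(e)=0$.

Suppose that $u(e)\ne0$. Remove from $e$ small discs around the points of type 3, and take the circle bundle over the rest which bounds a tubular neighbourhood in $S$. The fibre $\gamma_e$ is central in its fundamental group, so $\theta$ defines a homomorphism on that group. In its homology we have
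$$(e^2)_S\,\gamma_e+\sum_p\gamma_{e_p}=0,\qquad (e^2)_S=D_e\cdot e .$$
Hence $\Lambda u(e)=0$, and so $u=0$. ∎

**Lemma 3.4.** *Let $D_k$ be an invariant component. Suppose that the edges at $k$ which are not good at $k$ are compact and have negative definite intersection matrix on $D_k$. Then $k$ is good.*

*Proof.* By (F3) we have $R_k^2=0$, so $R_k=0$. For $\chi$ as above, the divisor $\sum\chi(\mu_k(e))\,e$ is supported on the edges which are not good. By (F2) it has degree zero on each of them, so it vanishes. ∎

### 3.3. Comparing two separatrices

**Proposition 3.5.** *Let $i_0,e_1,i_1,\dots,e_N,i_N$ be a path between two trace vertices, none of whose edges has a weak end. Then $\prod_s\mu_{i_{s-1}}(e_s)=1$.*

*Proof.* We construct a growing set $V\ni i_0$ of vertices and a function $\lambda\colon V\to\mathbb Q_{>0}$. An **exit** is an edge $e$ from some $i\in V$ to some $j\notin V$ with $\mu_i(e)\ne0$. We maintain two conditions.

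* **(a)** Every vertex of $V$ is good, and $\mu_i(e)=\lambda_j/\lambda_i$ for every edge $e$ with both ends $i,j$ in $V$.
* **(b)** For every exit $e$ from $i$ to $j$, the vertex $j$ is compact and $h_i\mu_i(e)<h_j$.

**Step 1.** *The initial set.*

Let $V_0$ be the connected component of $i_0$ in the subgraph spanned by the non-compact vertices, and put $\lambda_i=m_i$ on $V_0$. Condition (b) follows from (3.1). By (F4) and Lemma 3.3, condition (a) will follow once we show that a non-compact divisor $D_k$, joined to a good vertex by a non-compact edge, is good.

This edge meets $Y_o$ at a point $p$. There $r_k\ne0$ and all ratios of residues are rational, so every edge at $k$ through $p$ is good at $k$. The non-compact edges at $k$ are good too. Now $D_k$ maps properly onto a curve, with connected special fibre $D_k\cap Y_o$. The edges which are not good lie in this fibre and miss $p$. They are negative definite by Zariski's lemma, so Lemma 3.4 applies.

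**Step 2.** *Adding a vertex.*

Suppose that there is an exit. Choose one, say $e$ from $i$ to $k$, which maximises $\lambda_i\mu_i(e)/h_k$, and put $\lambda_k=\lambda_i\mu_i(e)$.

Use the real part of (F2) to eliminate $D_k|_{D_k}$ from $H|_{D_k}$. This gives
$$H|_{D_k}\equiv A^+-A^-,$$
where $A^+$ and $A^-$ are effective without common components. The components of $A^+$ are exactly the edges $e'$, from $k$ to some $j$, such that
$$h_k\operatorname{Re}\mu_k(e')>h_j .$$
By (b), they include every exit ending at $k$.

If $A_1$ is the part of $A^+$ on one connected component of its support, then $A_1^2=A_1\cdot(H+A^-)>0$. By the Hodge index theorem on $D_k$, the support of $A^+$ is connected, and the curves disjoint from it have negative definite intersection matrix.

Call an edge $e'$ from $k$ to $j$ **compatible** if $j\in V$, neither end is weak, and $\mu_k(e')=\lambda_j/\lambda_k$. The edge $e$ is compatible. Suppose that a compatible edge, with other end $j$, meets another component $e''$ of $A^+$, with other end $l$. The common point has the three branches $k,j,l$. Since $j$ is good, there we have $r_j,r_k\ne0$, and all ratios are rational. The third edge $e'''$ through the point joins $j$ to $l$, and
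$$\lambda_j\mu_j(e''')=\lambda_k\mu_k(e'')>\frac{\lambda_k}{h_k}\,h_l\ge0 .$$
If $l\notin V$, then $e'''$ is an exit, and this contradicts the choice of $e$. So $l\in V$, and $e''$ is compatible by (a). By connectedness, all components of $A^+$ are compatible.

It follows that every edge at $k$ which meets $A^+$ is good at $k$. The others are negative definite, so $k$ is good by Lemma 3.4. In particular $k$ is never weak. So every edge from $V$ to $k$ is an exit, lies in $A^+$, and is compatible. This proves (a) for $V\cup\{k\}$.

A new exit $e'$, from $k$ to $l$, does not lie in $A^+$. Hence $h_k\mu_k(e')\le h_l$. By (3.1) the vertex $l$ is compact, and the inequality is strict because $h_l/h_k$ is irrational. This proves (b).

**Step 3.** *Conclusion.*

After finitely many steps there are no exits, so the given path lies in $V$. Only compact vertices have been added, so $i_N\in V_0$. The product is therefore $m_{i_N}/m_{i_0}=1$. ∎

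### 3.4. Proof of Theorem 3.1

Move the given point slightly along $C$. We may then assume that over the disc $0\times\mathbb D$ there is no point of type 3, and that every edge or component of $D$ which meets the preimage of the disc dominates it.

Suppose that $\mathcal G_0$ is Poincaré–Dulac. It has the multivalued first integral $y/x^k-\log x$. So the $k$-th power of the holonomy of $\{x=0\}$ is the time $2\pi i$ flow of the vector field dual to $d(x^{-k})-dx/x$. Thus this holonomy has $\theta\ne0$.

The image of $\{x=0\}\times\mathbb D$ in $T$ has a strict transform in $Y$, which meets $D$ along a curve over the disc. A power of its holonomy around this curve is the holonomy just computed. So the curve is a trace curve with $\theta\neq0$, contradicting Lemma 3.3.

Hence $\mathcal G_0$ is reduced. It is defined by $\hat\omega=dx/x+b\,dy/y$ with $r:=b(0)\notin\mathbb Q_{<0}$, and we must show that $r=1$. If an element of $\Gamma$ exchanges the two formal separatrices, then $r^2=1$ and we are done. Otherwise we may choose $x$ and $y$ to be eigenfunctions of $\Gamma$. Then $\hat\omega$ is invariant, so it pulls back to the formal completion of $Y$ along the preimage of the disc.

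This pull-back is logarithmic. Along an exceptional component its residue is $\operatorname{ord}x+r\operatorname{ord}y\ne0$, so all these components are invariant. The strict transforms of $\{x=0\}$ and $\{y=0\}$ meet them along trace curves, and there their residues are $1$ and $r$. By Lemma 3.3, $r\ne0$.

The fibres of $\rho$ are connected. So these two trace vertices are joined by a path without weak ends, along which the product of the ratios is $r$. Proposition 3.5 gives $r=1$. ∎

## 4. First integrals on rational singularities

We need a variant of [CLN08] and [CS26, Theorem 4.7] which allows singularities in codimension two.

**Theorem 4.1.** *Let $P\in X$ be a germ with rational singularities, and suppose that $N^*_{\mathcal F}$ is generated by a reflexive form $\omega$. If $\mathcal F$ is exact outside an analytic subset $B$ of codimension at least three, then it is exact at $P$.*

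*Proof.* **Step 1.** *We construct a Godbillon–Vey sequence.*

We seek $\Theta=\sum\omega_kt^k$, with $\omega_k\in H^0(X,\Omega^{[1]}_X)$ and $\omega_0=\omega$, such that $dt+\Theta$ is integrable. With $d$ denoting the differential along $X$, this means
$$d\Theta=\Theta\wedge\partial_t\Theta .\tag{4.1}$$
Locally on $X\setminus B$ we have $\omega=u\,df$ with $u$ a unit, and $\Theta=\omega-t\,du/u$ is a solution.

Suppose that local solutions agree modulo $t^{k+1}$ on overlaps. By (4.1), their coefficients $\omega_{k+1}$ differ by holomorphic multiples of $\omega$. This gives a class in $H^1(X\setminus B,\mathcal O)$, which vanishes by (R2).

Now substitute $t+gt^{k+2}$ for $t$ in $dt+\Theta$, and divide by the coefficient of $dt$. This preserves integrability and $\omega_0,\dots,\omega_k$, and changes $\omega_{k+1}$ by $-(k+2)g\omega$. So the local solutions can be made to agree modulo $t^{k+2}$. In the limit we obtain $\Theta$, which extends across $B$ by reflexivity.

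**Step 2.** *We construct a formal first integral.*

Take a resolution $Y\to X$ whose reduced fibre $D$ over $P$ is a simple normal crossing divisor. Put $\mathcal C_j^p=\Omega^p_Y(\log D)(-jD)$. By (R1), the coefficients of $\Theta$ lie in $\mathcal C_1^1$. For $j\ge1$ the complex $\mathcal C_j^\bullet$ is exact at the points of $D$, by the radial homotopy formula. So $\mathcal C_j^\bullet/\mathcal C_{j+1}^\bullet$ is exact too.

We solve $d\Phi=\partial_t\Phi\cdot\Theta$, with $\Phi|_D=t$, on the successive thickenings $jD$, starting from $\Phi=t$. By (4.1), the error $\eta=d\Phi-\partial_t\Phi\cdot\Theta$ satisfies $d\eta=\Theta\wedge\partial_t\eta$. So if $\eta\in\mathcal C_j^1[[t]]$, then $d\eta\in\mathcal C_{j+1}^2[[t]]$. Hence there is locally a correction of $\Phi$ in $\mathcal C_j^0[[t]]$, unique modulo $\mathcal C_{j+1}^0[[t]]$, which moves the error into $\mathcal C^1_{j+1}[[t]]$.

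By uniqueness the local solutions glue. The theorem on formal functions gives $\Phi\in\widehat{\mathcal O}[[t]]$, where $\mathcal O=\mathcal O_{X,P}$. Then $\hat f=\Phi|_{t=0}$ vanishes at $P$, and $d\hat f$ is a unit times $\omega$.

The element $\hat f$ is not a proper power. Indeed, suppose that $\hat f=g^p$ with $p\ge2$. The module $\Omega^{[1]}_{X,P}/\mathcal O\omega$ remains torsion free after completion, so $dg\in\widehat{\mathcal O}\omega$. Then $g$ would be a unit, which it is not.

**Step 3.** *We prove convergence.*

At a general point $y\in D$, the foliation $\mathcal F_Y$ has a submersive first integral $s$ with $s(y)=0$. There $\hat f=\psi(s)$ for a formal series $\psi$ of some order $\ell\ge1$. Consider the induced map of analytic algebras $\alpha\colon\mathcal O\{s\}\to\mathcal O_{Y,y}$, which has generic rank $n$.

The ideal $(\psi(s)-\hat f)\subset\widehat{\mathcal O}[[s]]$ is prime of dimension $n$. This is because a formal change of $s$ turns its generator into $s^\ell-\hat f$, the ring $\widehat{\mathcal O}$ is normal, and $\hat f$ is not a proper power. So this ideal equals $\ker\hat\alpha$.

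Gabrielov's rank theorem [BCR21] states that if $\ker\hat\alpha$ has dimension equal to the generic rank, then so does $\ker\alpha$. A prime ideal of an analytic algebra stays prime on completion. Hence $\ker\alpha$ generates $\ker\hat\alpha$.

Let $W(z,s)\in\mathbb C[[z]][s]$ be the Weierstrass polynomial of $\psi(s)-z$. The completion of $\mathcal O\{s\}/\ker\alpha$ is $\widehat{\mathcal O}[s]/(W(\hat f,s))$. So $\mathcal O\{s\}/\ker\alpha$ is a finite free $\mathcal O$-module with basis $1,\dots,s^{\ell-1}$. Expressing $s^\ell$ in this basis shows that the coefficients of $W(\hat f,s)$ converge.

Finally, $W(z,0)$ is a unit times $z$. Therefore $f=W(\hat f,0)$ is holomorphic and $df$ is a unit times $\omega$. ∎

## 5. Malgrange's theorem

We can now prove the main result. Together with Lemma 1.1(1), it gives Theorem 0.1.

**Theorem 5.1.** *Let $\mathcal F$ be a canonical co-rank one foliation on a normal complex space $X$. Suppose that $\mathcal F$ is quasi-exact outside a closed analytic subset $B$ of codimension at least three.*

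*Then $\mathcal F$ is quasi-exact everywhere, and $X$ is klt.*

### 5.1. Proof of Theorem 5.1

Both conclusions are local and descend along quasi-étale covers. So we may assume that $X$ is a germ and $K_{\mathcal F}\sim0$. Let $\phi\colon X'\to X$ be given by Theorem 2.1.

Since $\phi$ is small, $N^*:=N^*_{\mathcal F_{X'}}\cong\omega_{X'}$. Moreover $\phi$ is an isomorphism wherever $K_X$ is $\mathbb Q$-Cartier, and in particular wherever $\mathcal F$ is quasi-exact. So it suffices to prove the first conclusion. We use induction on $d=\dim B$, the case $B=\emptyset$ being trivial.

**Step 1.** *Adapted connections.*

Choose $m$ such that $\mathcal L=\mathcal O_{X'}(mN^*)$ is invertible. Call a connection $\nabla\colon\mathcal L\to\Omega^{[1]}_{X'}\otimes\mathcal L$ **adapted** if, for every local generator $\omega$ of $N^*$ on the smooth locus,
$$\nabla(\omega^m)=m\beta\otimes\omega^m\qquad\text{with}\qquad d\omega=\beta\wedge\omega .$$
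Where adapted connections exist locally, they form a torsor under $N^*$. If one exists on a Galois quasi-étale cover of a germ, then averaging gives one on the germ. In particular they exist at quasi-exact points.

Let $\Xi\subset\phi^{-1}(B)$ be the set of points near which there is no adapted connection. This set is analytic. Indeed, write a generator of $\mathcal L$ as $\omega^m$, with $\omega$ multivalued. Then $\Xi$ is locally the support of the class of $d\omega\otimes\omega^{-1}$ in the coherent cokernel of
$$\Omega^{[1]}_{X'}\to\mathcal Hom(N^*,\Omega^{[2]}_{X'}),\qquad\beta\mapsto\beta\wedge(\,\cdot\,).$$

**Step 2.** *If $Z$ is a component of $\phi^{-1}(B)$ of codimension two with $\dim\phi(Z)=d$, then $Z\not\subset\Xi$.*

By Proposition 1.2 we may assume that $\mathcal F_{X'}$ has reduced or Poincaré–Dulac transverse type $\mathcal G_0$ along a non-empty open subset of $Z$. Cut $X'$ by $d$ general hyperplanes pulled back from $X$ and by $n-3-d$ general $\phi$-very ample divisors. We choose them so that the resulting normal threefold $T$ meets this open subset transversally. At such an intersection point, the restricted foliation has the same transverse type $\mathcal G_0$.

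The set $T\cap\phi^{-1}(B)$ has dimension one and has discrete image in $X$. Outside it, $T\to X$ is an embedding, and the restricted foliation is quasi-exact by Lemma 1.1(3). So Theorem 3.1 applies to the Stein factorisation of $T\to X$.

It follows that $\mathcal G_0$ is defined by a form $\omega$ with linear part $d(xy)$. The two coefficients of $\omega$ generate the maximal ideal of $\mathbb C\{x,y\}$, and $d\omega$ vanishes at the origin. Hence $d\omega=\beta\wedge\omega$ for a holomorphic form $\beta$. This gives an adapted connection on the smooth chart, and so $Z\not\subset\Xi$.

**Step 3.** *Conclusion.*

Let $B_1$ be the union of the images of the codimension two components of $\Xi$. By Step 2, $\dim B_1<d$, and $B_1=\emptyset$ if $d=0$.

Let $U\subset X\setminus B_1$ be a Stein open set and put $U'=\phi^{-1}(U)$. Then $\Xi$ has codimension at least three in $U'$. By (R2) and Grauert–Riemenschneider vanishing,
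$$H^1(U'\setminus\Xi,N^*)=H^1(U',\omega_{X'})=0 .$$
So $\mathcal L$ has an adapted connection on $U'\setminus\Xi$, and it extends to $U'$ by reflexivity. By (R1), it induces a holomorphic connection on the pull-back of $\mathcal L$ to a resolution. Hence $\mathcal L$ has degree zero on every compact curve in $U'$.

But $\mathcal L$ is $\phi$-ample. So $\phi$ is an isomorphism over $U$. Thus $U$ is klt and $N^*_{\mathcal F}$ is $\mathbb Q$-Cartier on $U$.

Near any point of $U$, take the index one cover of $N^*_{\mathcal F}$. It is klt, and by Lemma 1.1(2) the foliation on it is exact outside the preimage of $B$. By Theorem 4.1 it is exact everywhere. So $\mathcal F$ is quasi-exact outside $B_1$, and we conclude by induction. ∎

### 5.2. Classification

**Theorem 5.2.** *Let $P\in X$ and $\mathcal F$ be as in Theorem 5.1. After a quasi-étale $\mathbb Z/m_1\times\mathbb Z/m_2$-cover of the germ, $X$ is Gorenstein and canonical, $N^*_{\mathcal F}=\mathcal O_X\,df$, and $(X,X_t)$ is log canonical for every fibre $X_t=f^{-1}(t)$. In particular the fibres are Gorenstein and semi-log canonical.*

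*Conversely, let $f$ be a function on a Gorenstein canonical germ such that all pairs $(X,X_t)$ are log canonical. Then $df$ defines an exact canonical foliation.*

*Proof.* Take the compositum of the index one covers of $K_X$ and $K_{\mathcal F}$. Its Galois group is a subgroup of a product of two cyclic groups, so it has the stated form. The cover is klt with Cartier canonical class, hence Gorenstein and canonical. The foliation on it is exact by Lemma 1.1(2).

Whenever $N^*_{\mathcal F}=\mathcal O_X\,df$, we have $K_{\mathcal F_Y}=K_Y-\operatorname{div}(df)$ on any resolution $Y$, cf. [CS26, §3]. Hence
$$a(E,\mathcal F)=\begin{cases}a(E,X)&\text{if }f\text{ is non-constant on }E,\\ a(E,X,X_t)+1&\text{if }f(E)=t.\end{cases}$$
Both directions follow. ∎

### 5.3. Examples

**Example 5.3.** Let $X=\{xy=zw\}$ and let $f$ be a general quadratic form. Blowing up the vertex resolves $(X,X_0)$, and the exceptional divisor has $a(E,\mathcal F)=0$. So $df$ defines an isolated canonical singularity which is not terminal, on a germ which is not $\mathbb Q$-factorial.

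**Example 5.4.** The foliation on $\mathbb C^n$ defined by $dx_1/x_1+\sqrt2\,dx_2/x_2$ is canonical and has no first integral at the origin. Its singular set has codimension two.

**Example 5.5.** Let $X$ be a cone over an abelian variety of dimension at least two. Pull back a linear co-rank one foliation with Zariski dense leaves, cf. [SS22, §6]. The result is log canonical and smooth outside the vertex, and has no first integral there.

**Example 5.6.** Let $X$ be a Hilbert modular cusp of dimension $n\ge3$, and let $\mathcal F$ be defined by $dz_1$. It is smooth outside the cusp. Let $Y$ be a toroidal resolution with exceptional divisor $E$. At a corner of $E$ we have $dz_1=\sum\alpha_i\,dx_i/x_i$, with the $\alpha_i$ linearly independent over $\mathbb Q$. So $\mathcal F_Y$ has simple singularities and $\mathcal F$ has no first integral.

Both $K_Y+E$ and $N^*_{\mathcal F_Y}+E$ are flat, so $K_{\mathcal F_Y}\equiv0$ over $X$. Thus $\mathcal F$ is canonical in the numerical sense, and the hypothesis that $K_{\mathcal F}$ be $\mathbb Q$-Cartier cannot be replaced by its numerical version.

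## 6. A question

Theorem 5.1 characterises the canonical foliations which have a first integral with reduced fibres, up to a quasi-étale cover. We have not been able to settle the corresponding statement for arbitrary first integrals.

**Question 6.1.** Let $\mathcal F$ be a canonical co-rank one foliation on a normal germ. If $\mathcal F$ has local holomorphic first integrals outside codimension three, does it have one at every point?

For the transverse type $d(x^py^q)$ with $p\ne q$, property (F4) fails and there is no adapted connection. So the method above does not apply as it stands.
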